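\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\tu}{\tilde u}
\newcommand{\tz}{\tilde z}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}

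\begin{document}

\title[Global solutions and sharp lifespans]{Global solutions and sharp lifespans for 1D quasilinear dispersive equations with general dispersion relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ifrim and Tataru conjectured that, on the real line, Sobolev data of size $\epsilon\ll1$ with no spatial localization lead to global dispersive solutions for cubic defocusing flows, and to a lifespan of at least $\epsilon^{-8}$ for cubic conservative flows. For quasilinear problems these conjectures had been proved for the Schr\"odinger dispersion relation.

We prove both conjectures, at high regularity, for quasilinear flows with any strictly convex dispersion relation of polynomial type. No exact conservation law is assumed, and the defocusing coefficient may vanish. For dispersion relations of Klein--Gordon type we also allow quadratic terms, and do not require phase rotation symmetry.

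We then prove a converse. For generic conservative focusing flows with phase rotation symmetry, some solutions of size $\epsilon$ grow to a fixed size within time $O(\epsilon^{-8})$. Thus the conjectured lifespan is optimal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On the real line a cubic nonlinearity is too strong to be a perturbation over long times. For small data which decay at infinity it produces a logarithmic phase correction, and this modified scattering is well understood for many models, see e.g. \cite{HN,D}. If the data are only small in a Sobolev space, then waves with nearly equal velocities may interact for a very long time, and the sign of the interaction decides the outcome. Ifrim and Tataru \cite{IT1,IT2,IT-c} proposed the following picture.

\begin{conjecture}\label{c1}
For a one dimensional dispersive flow whose cubic nonlinearity is conservative and defocusing, all solutions with small Sobolev data are global and obey dispersive bounds.
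\end{conjecture}

\begin{conjecture}\label{c2}
If the nonlinearity is only conservative, then solutions with data of size $\epsilon$ keep this size for a time of order $\epsilon^{-8}$.
\end{conjecture}

On the basis of soliton heuristics they also expect $\epsilon^{-8}$ to be optimal for generic focusing problems \cite{IT3,IT-c}.

Both conjectures are known for the Schr\"odinger dispersion relation, in the semilinear case \cite{IT1,IT2} and in the quasilinear case \cite{IT3}; see also \cite{IT5} for negative Sobolev spaces. Conjecture~\ref{c1} is proved in \cite{IT4} for general dispersion relations and a range of semilinear nonlinearities. All of these results assume phase rotation symmetry. For quasilinear Klein--Gordon equations, which lack this symmetry, Huang, Ifrim and Tataru \cite{HIT} obtained the lifespan $\epsilon^{-4}$.

In this article we prove both conjectures for quasilinear flows with general dispersion relations and sufficiently regular data, and we establish the generic optimality of the exponent $8$.

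\subsection{Quasilinear dispersive problems on the line}
We consider complex solutions of
\begin{equation}\label{eq}
i\partial_tu-a(D)u=N(u),\qquad u(0)=u_0\in H^s(\R).
\end{equation}

\emph{I. The dispersion relation.} As in \cite{IT4}, but with no excluded exponent, we assume:
\begin{itemize}
\item[\textbf{(A)}] $a$ is real and smooth, and for some $\gamma\in\R$ we have $a''(\xi)\approx\la\xi\ra^\gamma$ and $|a^{(j)}(\xi)|\lesssim_j\la\xi\ra^{\gamma+2-j}$ for $j\ge2$.
\end{itemize}
The size of the group velocity $v=a'$ is measured by
\[
\Lambda(\xi)=1+\int_0^{|\xi|}\la r\ra^\gamma\,dr .
\]
Nonlinear terms of order $\Lambda$ are borderline semilinear. Those of order $\la\xi\ra\Lambda$ have the same order as $a(D)$.

\medskip
\emph{II. The nonlinearity.} An $n$-linear form with signs $\sigma_j=\pm1$ and symbol $m$ is linear in the entries with $\sigma_j=1$, antilinear in the others, and maps $(e^{i\xi_1x},\dots,e^{i\xi_nx})$ to $m(\xi)e^{i\kappa x}$. We write
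\[
\kappa=\sum\sigma_j\xi_j,\qquad \Omega=\sum\sigma_ja(\xi_j),
\]
and call $\sum\sigma_j$ the \emph{charge}. Forms of charge zero are \emph{neutral}. We say that $m$ has \emph{order $W$} if, for each $j$, in the region where $|\xi_j|$ is largest,
\[
|\partial^\alpha m|\le C_\alpha W(\xi_j)\la\xi_j\ra^{-\alpha_j}\max_{l\ne j}\la\xi_l\ra^{\nu_\alpha}
\]
for all $\alpha$ and some exponents $\nu_\alpha$.
\begin{itemize}
\item[\textbf{(N)}] $N(u)=g[u](x,D)u+N^0(u)$, where $N^0$ is a finite sum of forms of degree at least two and order $\Lambda$. The function $g[u](x,\xi)$ is \emph{real valued}, and is a finite sum of forms in $u$ of degree at least one, with symbols $g(\xi;\eta)$. As functions of $(\xi,\eta)$, these have order $\la\xi\ra\Lambda$ where $|\xi|$ is largest, and order $\Lambda$ elsewhere.
\end{itemize}
We also assume one of the following:
\begin{itemize}
\item[\textbf{(G)}] Phase rotation symmetry: $N^0$ has charge one and $g$ is neutral.
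\item[\textbf{(K)}] Klein--Gordon type dispersion: $\ell(\xi):=a(\xi)-\xi a'(\xi)>0$ for all $\xi$.
\end{itemize}
Under (K), quadratic terms and all sign patterns are allowed.

\medskip
\emph{III. The resonant interactions.} Under (G) or (K), for each $\xi$ there is a unique formal family of periodic solutions, the \emph{Stokes waves}
\begin{equation}\label{stokes}
\begin{gathered}
u=Ae^{i\xi x}+\sum_{j+l\ge2,\ j-l\ne1}u_{jl}(\xi)A^j\bar A^le^{i(j-l)\xi x},\\
i\dot A=\big(a(\xi)+c_3(\xi)|A|^2+c_5(\xi)|A|^4+\cdots\big)A,
\end{gathered}
\end{equation}
see Section~\ref{s:stokes}. Under (G) the sum is absent, and $c_3(\xi)$, $c_5(\xi)$ are the diagonal values of the cubic and quintic symbols of $N$. The conservative and defocusing conditions are:
\begin{itemize}
\item[\textbf{(C)}] $c_3(\xi)$ is real for all $\xi$.
\item[\textbf{(D)}] $c_3(\xi)\ge0$ and $|\Im c_5(\xi)|\lesssim\la\xi\ra^\nu c_3(\xi)$ for all $\xi$ and some $\nu$.
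\end{itemize}
The sign in (D) is Lighthill's criterion for modulational stability \cite{L}. We call the flow \emph{strictly defocusing} if $c_3(\xi)\gtrsim\la\xi\ra^{-\nu}$ for some $\nu$. This implies (D).

\subsection{The main results}
We begin with Conjecture~\ref{c1}.

\begin{theorem}\label{t:global}
Assume (A), (N), (D), and either (G) or (K). Let $s$ be sufficiently large and $\|u_0\|_{H^s}\le\epsilon\ll1$. Then \eqref{eq} has a unique global solution $u\in L^\infty(\R;H^s)$, and the following bounds hold.
\begin{enumerate}[label=(\roman*)]
\item Uniform Sobolev bound: $\|u\|_{L^\infty_tH^s_x}\le2\epsilon$.
\item Dispersive decay: $\|\la D\ra^{s/4}u\|_{L^6_tL^\infty_x}\lesssim\epsilon$, and $\|u(t)\|_{L^\infty}\to0$ as $|t|\to\infty$.
\item Strichartz bound, if the flow is strictly defocusing: $\|\la D\ra^{s/4}u\|_{L^6_{t,x}}\lesssim\epsilon^{2/3}$.
\item Bilinear bound, if the flow is strictly defocusing or (G) holds:
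\[
\sup_{h\in\R}\|\partial_x(u\,\bar u^h)\|_{L^2_{t,x}}\lesssim\epsilon^2,\qquad u^h(t,x):=u(t,x+h).
\]
\end{enumerate}
\end{theorem}

The same argument gives Conjecture~\ref{c2}.

\begin{theorem}\label{t:long}
Replace (D) by (C) in Theorem~\ref{t:global}. Then there is a unique solution for $|t|\le c\,\epsilon^{-8}$, with $c>0$ independent of $\epsilon$, and it satisfies $\|u(t)\|_{H^s}\le2\epsilon$.
\end{theorem}

Next we consider the real quasilinear Klein--Gordon equation
\begin{equation}\label{kg}
\Phi_{tt}-\Phi_{xx}+\Phi=g_0\Phi_{tx}+g_1\Phi_{xx}+f .
\end{equation}
Here $g_0,g_1,f$ are smooth functions of $(\Phi,\Phi_t,\Phi_x)$, and $g_0,g_1,f,\nabla f$ vanish at zero. We define $c_3,c_5$ by \eqref{stokes}, using the equation for $w=\la D\ra\Phi+i\Phi_t$.

\begin{theorem}\label{t:kg}
Let $s$ be sufficiently large and $\|w(0)\|_{H^s}\le\epsilon\ll1$. Under (C), the solution of \eqref{kg} exists and satisfies $\|w(t)\|_{H^s}\lesssim\epsilon$ for $|t|\le c\,\epsilon^{-8}$. Under (D) this holds for all $t$, and $w$ satisfies parts (ii) and (iii) of Theorem~\ref{t:global}.
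\end{theorem}

Here $c_3$ is an algebraic function, so the flow is strictly defocusing as soon as $c_3>0$. For instance, the right hand side $(\Phi_x^2)_x-\Phi^3$ gives $c_3=(9+8\xi^6)/(24\la\xi\ra^3)$.

Our last result is the converse. In it $c_3(\xi_1,\xi_2,\xi_3)$ is the full cubic symbol, with signs $(+,-,+)$ and symmetric in $\xi_1,\xi_3$.

\begin{theorem}\label{t:sharp}
Assume (A), (N), (G), and that $\Im c_3$ and $\nabla\Im c_3$ vanish on the diagonal. Suppose that at some frequency $\xi_0$
\[
c_3(\xi_0)<0,\qquad \Gamma:=|c_3(\xi_0)|\,\partial_1^2\Im c_3(\xi_0,\xi_0,\xi_0)+a''(\xi_0)\,\Im c_5(\xi_0)\ne0 .
\]
Then for each large $s$ there are $\epsilon_0,C>0$ with the following property. For every small $\epsilon$ there is a Schwartz function $u_0$ with $\|u_0\|_{H^s}\le\epsilon$ for which \eqref{eq} has no solution on $|t|\le C\epsilon^{-8}$ with $\|u\|_{L^\infty H^s}\le\epsilon_0$.
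\end{theorem}

\begin{remark}[On the hypotheses]
The conservative condition in \cite{IT3,IT4} also requires $\nabla\Im c_3=0$ on the diagonal, and it is asked in \cite{IT-c} whether this is needed. Theorems~\ref{t:global} and \ref{t:long} show that at high regularity it is not.

If (K) fails, then $a(q\xi)=qa(\xi)$ for some $\xi$ and some $q\in\{-1,3\}$. For a general nonlinearity the expansion \eqref{stokes} then breaks down, so some restriction such as (G) is needed to define $c_3$.
\end{remark}

\begin{remark}[On what is not proved]
The regularity $s$ is large, so we do not recover the low regularity thresholds of \cite{IT1,IT3,IT4,IT5}. Outside Theorem~\ref{t:kg} the nonlinearity is polynomial, and its principal part acts on $u$ and not on $\bar u$.
\end{remark}

Our framework comes from \cite{IT1,IT3,IT4}. We take from there the corrected density-flux identities, the translation parameter in the bilinear bounds, and the quartic correction of \cite{IT4} which turns the interaction Morawetz identity into a square. These build on normal forms \cite{Sh}, modified energies \cite{HITW}, and the interaction Morawetz estimates of \cite{CKSTT,PV}. We add the following ideas.

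\medskip
\emph{1. One interaction functional.} We replace the dyadic family of conservation laws by two laws, of orders $2s$ and $2s_0$ with $1\ll s_0\ll s$, whose symbols have an increasing ratio. Their interaction gives a bilinear bound with no loss in the higher frequency. We can then afford polynomial losses in the third largest frequency, as in the symbol classes of Delort and Szeftel \cite{DS}. The quasilinear structure enters through one commutator computation.

\medskip
\emph{2. Evaluation on Stokes waves.} The bilinear bound controls $u$ in $L^6_tL^\infty_x$. After normal form reductions these two bounds control every error except the diagonal value of a sextic symbol. We find that value by substituting \eqref{stokes} into the identities, so the corrections never have to be computed.

\medskip
\emph{3. Growth from the same conservation laws.} In the focusing case small solitons slowly gain mass, as adiabatic perturbation theory predicts \cite{KN}. We build approximate solutions of high order, following Grenier's method \cite{G}. Their stability comes from the second variation of our conservation laws and Weinstein's coercivity estimate \cite{W}.

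\subsection{An outline of the paper}
Section~\ref{s:prelim} introduces the symbol classes and the Stokes waves, and Section~\ref{s:bi} contains the multilinear estimates. The density-flux and interaction Morawetz identities are derived in Sections~\ref{s:df} and \ref{s:mor}. Theorems~\ref{t:global} and \ref{t:long} are proved in Section~\ref{s:boot}, Theorem~\ref{t:kg} in Section~\ref{s:kg}, and Theorem~\ref{t:sharp} in Section~\ref{s:sharp}.

\section{Notations and preliminaries}\label{s:prelim}

\subsection{Conventions}
We use a dyadic partition $1=\sum_{\lambda\ge1}p_\lambda$ with $p_\lambda\ge0$. Here $p_1$ is supported in $|\xi|\le2$, and the other $p_\lambda$ in $\lambda/2\le|\xi|\le2\lambda$. We write $u_\lambda=p_\lambda(D)u$, and $\tilde P_\lambda$ for a wider cutoff equal to one on the support of $p_\lambda$. The even bump $0\le\chi\le1$ equals one on $[-\frac12,\frac12]$ and is supported in $[-1,1]$. Divided differences are denoted by $f[\xi,\eta]=(f(\xi)-f(\eta))/(\xi-\eta)$. The \emph{diagonal} is the set $\xi_1=\dots=\xi_n$.

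The letter $\nu$ denotes exponents which may change from line to line. They never depend on $s$ or on the index $k$ below, although implicit constants may. The proof has finitely many steps, each using finitely many derivatives of symbols. Accordingly, the bounds in Definition~\ref{d:class} are required only up to a fixed finite order, and we take $k\ge k_0$ with $k_0$ large compared to this order.

Passing to a moving frame, we may assume $v(0)=0$. This does not change $\ell$, $c_3$ or $c_5$. By integrating (A) we get $|a^{(j)}|\lesssim\la\xi\ra^{1-j}\Lambda$ for $j\ge0$, and $|v|\approx\Lambda$ for $|\xi|\ge1$. We also get
\begin{equation}\label{trans}
|v(\xi)-v(\eta)|\gtrsim\Lambda(\xi)\la\eta\ra^{-\nu}\qquad\text{for }|\xi|\ge2\la\eta\ra .
\end{equation}

\subsection{Densities and symbol classes}
A \emph{density} is a finite sum of forms of degree $n\ge2$ with symbols supported in $|\kappa|\lesssim1$. Each entry is assigned one of two solutions $u,z$. Under (G) all our densities will be neutral.

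Let $\lambda_1\ge\lambda_2\ge\cdots$ be the numbers $\la\xi_j\ra$ in decreasing order, with $\lambda_3=1$ if $n=2$. Then $\lambda_1\approx\lambda_2$. We distinguish the \emph{balanced} region $\lambda_1\lesssim\lambda_3$ and the \emph{unbalanced} regions $\cU_{ij}$, where $\lambda_1\gg\lambda_3$ and $\xi_i,\xi_j$ are the two high frequencies. In $\cU_{ij}$ we use the vector field $X=\sigma_i\partial_i-\sigma_j\partial_j$, which annihilates $\kappa$. A symbol has \emph{weight $W$} in $\cU_{ij}$ if
\[
|X^l\partial^\alpha m|\lesssim W\lambda_1^{-l}\lambda_3^\nu .
\]
In weights, $\Lambda$ stands for $\Lambda(\lambda_1)$.

\begin{definition}\label{d:class}
A density is in $\cF^k$ if its symbols satisfy $|\partial^\alpha m|\lesssim\lambda_1^{k+\nu}$ in the balanced region and have weight $\lambda_1^k\Lambda$ in each $\cU_{ij}$. It is in $\cE^k$ if, in addition, the weight in $\cU_{ij}$ is $\lambda_1^k$ when the entries $i,j$ are a solution and its own conjugate, and $\lambda_1^{k-1}$ otherwise.
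\end{definition}

Smooth cutoffs to these regions preserve the classes. Let $\pi$ be the projection onto $H=\{\kappa=0\}$ along the last coordinate. By Taylor's formula,
\begin{equation}\label{restrict}
m=\chi(\kappa)\,m\circ\pi+i\kappa r .
\end{equation}
Both $\chi(\kappa)m\circ\pi$ and $r$ have the same weights as $m$, since $\pi$ commutes with $X$ and moves points by a bounded distance. So modulo $\partial_x\cF^k$ only the restriction to $H$ matters, and symbols given on $H$ can be extended.

Our pointwise control norm is
\[
\cA(u)=\sup_\lambda\lambda^{s/2}\|u_\lambda\|_{L^\infty}\lesssim\|u\|_{H^s}.
\]

\begin{lemma}\label{l:kernel}
Let $F\in\cF^k$ have weight $W\ge\lambda_1^{k-1}$ in all $\cU_{ij}$. Each dyadic piece of $F$ is an integral of products of translated dyadic pieces of the entries, against a kernel $K(h_1,\dots,h_n)$ with
\[
\int\la h\ra^2|K(h)|\,dh\lesssim W\lambda_3^\nu .
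\]
In particular, if $W=\lambda_1^k$ and $s\gg\nu$, then
\begin{equation}\label{fixed}
\|F(u_1,\dots,u_n)\|_{L^1_x}\lesssim\sum_{i<j}\|u_i\|_{H^{k/2}}\|u_j\|_{H^{k/2}}\prod_{l\ne i,j}\cA(u_l).
\end{equation}
\end{lemma}

\begin{proof}
The weighted $L^1$ norm of a kernel is bounded by the $H^{n+2}$ norm of its symbol. This suffices in the balanced region. In $\cU_{ij}$ we use the same bound in the coordinates $\xi_i/\lambda_1$, $\kappa$ and $(\xi_l)_{l\ne i,j}$. There the localized symbol has derivatives $O(W\lambda_3^\nu)$ and support of volume $O(\lambda_3^{n-2})$, and the dual variables control $|h|$. The bound \eqref{fixed} follows from the H\"older and Cauchy--Schwarz inequalities.
\end{proof}

Let $D_t$ denote the time derivative of a density computed from \eqref{eq}. The next lemma is where the reality of $g$ is used.

\begin{lemma}\label{l:Dt}
If $e\in\cE^k$ then $D_te\in\cF^k$. Also, $\cF^k$ is preserved when an entry is replaced by a bilinear form whose symbol is supported in $|\xi_1-\xi_2|\le1$ and has polynomially bounded derivatives.
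\end{lemma}

\begin{proof}
The linear part of $D_t$ multiplies the symbol by $-i\Omega$. In $\cU_{ij}$ this factor has weight $\lambda_1\Lambda$, and weight $\Lambda$ if $\sigma_i=-\sigma_j$. Hence the linear part lies in $\cF^k$.

Now insert $N$ into one entry of $e$. The largest and third largest frequencies of $e$ are bounded by a multiple of those of the new form. This gives the bound in the balanced region. In an unbalanced region of the new form there are three cases.

If neither high frequency is an input of $N$, then $X$ acts only on $e$, and the symbol of $N$ is $O(\lambda_3^\nu)$.

If both are inputs of $N$, then all frequencies of $e$ are $O(\lambda_3)$. The new symbol and its derivatives are $O(\lambda_3^{k+\nu}\lambda_1^{\nu'})$, with $\nu'$ depending only on $N$. For $k\ge\nu'+l$ this is $O(\lambda_1^{k-l}\lambda_3^{\nu+\nu'+l})$.

If exactly one is an input of $N$, then $X$ acts as the corresponding field on $e$, and as the derivative in the largest input on $N$. The weight of $e$ is multiplied by the order of $N$. This gives $\lambda_1^k\Lambda$, with one exception: the high entries $i,j$ of $e$ are a solution and its conjugate, and the high input is the variable $\xi$ of $g$. Since $g[u]$ is real, the two exceptional contributions add up to
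\begin{equation}\label{comm}
-i\big[e(\xi_i+\zeta,\xi_j,\dots)\,g(\xi_i;\eta)-e(\xi_i,\xi_j-\zeta,\dots)\,g(\xi_j;\eta)\big],
\end{equation}
where $\zeta$ is the output frequency of $g[u]$. The two arguments of $e$ differ by $\zeta X$, and $|\zeta|+|\xi_i-\xi_j|\lesssim\lambda_3$. Taylor's formula gains the factor $\lambda_1^{-1}\lambda_3^\nu$, as needed.

For the last statement only the first two cases occur.
\end{proof}

\subsection{Resonances}
For a neutral quartic form we order the signs as $(+,-,+,-)$. On $H$ we use the coordinates
\[
\zeta=\tfrac14\sum\xi_j,\qquad x_1=\xi_1-\xi_2=\xi_4-\xi_3,\qquad x_2=\xi_1-\xi_4=\xi_2-\xi_3 .
\]
The \emph{resonant set} is $\{x_1x_2=0\}\subset H$.

\begin{lemma}\label{l:res}
The following hold on $H$.
\begin{enumerate}[label=(\alph*)]
\item In $\cU_{ij}$ with $\sigma_i=\sigma_j$ we have $|\Omega|\approx\lambda_1\Lambda$.
\item For neutral quartic forms, $\Omega/(x_1x_2)$ is smooth and $\gtrsim\lambda_1^{-\nu}$. In $\cU_{12}\cup\cU_{34}$ the quotient $\Omega/x_1$ has weight $\Lambda$ and modulus $\gtrsim\Lambda\lambda_3^{-\nu}$. The same holds for $\Omega/x_2$ in $\cU_{14}\cup\cU_{23}$.
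\item Under (K), $\Lambda$ is bounded, and $|\Omega|\gtrsim\lambda_3^{-\nu}$ for cubic forms and for quartic forms of nonzero charge. Moreover, for each integer $q\ne1$,
\begin{equation}\label{harm}
|a(q\zeta)-qa(\zeta)|\gtrsim\la\zeta\ra^{-\nu},\qquad \ell(\zeta)\gtrsim\la\zeta\ra^{-\nu}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\pm\Omega=a(\xi_i)+a(-\xi_i)+O(\lambda_3\Lambda)$, and $a(\xi)+a(-\xi)\approx|\xi|\Lambda$ for large $|\xi|$.

(b) This follows from \eqref{trans} and
\[
\Omega=x_1x_2\int_0^1\!\!\int_0^1a''(\xi_3+t_1x_1+t_2x_2)\,dt_1dt_2=x_1\big(a[\xi_1,\xi_2]-a[\xi_3,\xi_4]\big).
\]

(c) Since $\ell'=-\xi a''$ and $\ell>0$, we must have $\gamma<-2$ and $\ell(\xi)\gtrsim\la\xi\ra^{\gamma+2}$. Comparing $a$ with its tangent line at $\zeta=\eta_1+\dots+\eta_n$ gives
\[
a(\eta_1)+\dots+a(\eta_n)\ge a(\zeta)+(n-1)\ell(\zeta).
\]
Together with $a(0)=\ell(0)>0$ this proves \eqref{harm}. It also proves $|\Omega|\gtrsim\lambda_1^{-\nu}$, because at most one sign differs from the others.

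By (a) it remains to consider $\cU_{ij}$ with $\sigma_i=-\sigma_j$. The other signs are then equal. Writing $a[\xi_i,\xi_j]=v(\zeta)$ with $|\zeta|\approx\lambda_1$, we get
\[
\pm\Omega=\sum_{l\ne i,j}\big(a(\xi_l)-v(\zeta)\xi_l\big)=\sum_{l\ne i,j}\Big(\ell(\zeta)+\int_{\xi_l}^\zeta(r-\xi_l)a''(r)\,dr\Big)\gtrsim\lambda_3^\gamma.\qedhere
\]
\end{proof}

\subsection{Stokes waves and traces}\label{s:stokes}
We seek a formal substitution $u=\Psi(w)=w+\Psi_2(w)+\cdots$ which maps solutions of
\begin{equation}\label{reduced}
i\partial_tw=a(D)w+C_3(w)+C_5(w)+\cdots
\end{equation}
to solutions of \eqref{eq}. Here $C_n$ has charge one, and $\Psi_n$ has no terms of charge one. Their symbols $c_n$, $\Psi_n$ are needed only as germs along the diagonal. In degree $n$ the equation reads
\[
(\Omega-a(\kappa))\Psi_n+c_n=\text{terms already known}.
\]
On the diagonal, $\Omega-a(\kappa)=qa(\xi)-a(q\xi)$ for charge $q$. Under (K), \eqref{harm} therefore gives a unique solution, with polynomially bounded derivatives on the diagonal. Under (G) we take $\Psi(w)=w$. Setting $w=Ae^{i\xi x}$ gives \eqref{stokes}.

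For a density $F(u,z)$, let $\tr F$ be the neutral part of $F(\Psi(Ae^{i\xi x}),\Psi(Be^{i\xi x}))$. This is a formal series in $A,\bar A,B,\bar B$, with coefficients depending on $\xi$. We denote its part of degree $n$ by $\tr_nF$. The part of lowest degree consists of the diagonal values of the neutral symbols of lowest degree. By construction,
\begin{equation}\label{trace}
\tr\partial_xF=0,\qquad \tr D_tF=\frac d{dt}\tr F,\qquad \frac d{dt}|A|^2=2\Im c_5|A|^6+O(|A|^8),
\end{equation}
where the last relation uses (C). We assume (C) from now on.

Under (K), Lemma~\ref{l:res}(c) shows that $\Psi_2$ is defined everywhere. Let $\Psi_2^\chi$ have the symbols $\chi(\xi_1-\xi_2)\Psi_2$, and set
\[
\tu=u-\Psi_2^\chi(u),\qquad\text{so that}\qquad \tu\circ\Psi(w)=w+O(w^3).
\]
Under (G), $\tu=u$. For $u$ small in $H^s$ we have $\|\tu\|_{H^s}\approx\|u\|_{H^s}$ and $\cA(\tu)\approx\cA(u)$.

\section{Bilinear and multilinear bounds}\label{s:bi}

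Until the end of Section~\ref{s:apriori}, $u\in C([0,T];H^\infty)$ is a solution satisfying
\begin{equation}\label{boot}
\|u\|_{L^\infty H^s}\le2\epsilon,
\end{equation}
and $z$ is a translate of $u$. Space-time norms are taken over $[0,T]\times\R$. All constants are independent of $T$ and of the translation. We write $\cA=\cA(u)$.

\subsection{The bilinear norm}
Let $1\ll s_0\ll s$, and set
\[
\psi=\la\xi\ra^{2s_0},\qquad \tau=\xi\la\xi\ra^{2s-2s_0-1},
\]
\[
q=(\xi-\eta)q_0,\qquad q_0=\big(\psi(\xi)\psi(\eta)\,\tau[\xi,\eta]\,v[\xi,\eta]\big)^{1/2}.
\]
Since $\tau'\approx\la\xi\ra^{2s-2s_0-1}$, by (A) and \eqref{trans} we have
\begin{equation}\label{q0}
|\partial^\alpha q_0|\lesssim q_0,\qquad \mu^{-\nu}\lesssim\frac{q_0}{\lambda^{s-1}\Lambda(\lambda)^{1/2}\mu^{s_0}}\lesssim\mu^\nu .
\end{equation}
Here $\lambda\ge\mu$ are $\la\xi\ra,\la\eta\ra$ in decreasing order, and $\nu$ depends only on $\gamma$. Let $Q$ be the form with symbol $q$ and signs $(+,-)$, and define
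\[
\cB=\sup_{h\in\R}\|Q(\tu,\tu^h)\|_{L^2_{t,x}}^2<\infty .
\]

\begin{lemma}\label{l:bi}
Let $w,w'$ be translates of $\tu$.
\begin{enumerate}[label=(\alph*)]
\item There are $\beta_\lambda$ with $\sum\beta_\lambda^2\lesssim\cB$ such that, for $8\mu\le\lambda$ and all $h$,
\[
\|w_\lambda(w'_\mu)^h\|_{L^2_{t,x}}\lesssim\la h\ra\beta_\lambda\lambda^{-s}\Lambda(\lambda)^{-1/2}\mu^{-s_0/2}.
\]
\item If $\mu\approx\lambda$, then the form with symbol $\xi_1-\xi_2$ and any signs, applied to $(w_\lambda,w'_\mu)$, has $L^2_{t,x}$ norm $\lesssim\cB^{1/2}\lambda^{-s-s_0/2}$.
\item $\int_0^T\cA^6\,dt\lesssim\epsilon^2\cB$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a form $M$ with signs $(+,-)$ and symbol $m(\xi,\eta)$, put
\[
[m]^2=\int\la h\ra^{-2}\|M(w,w'^h)\|_{L^2_{t,x}}^2\,dh .
\]
Then $[q]^2\lesssim\cB$. By Plancherel's theorem in $(x,h)$, $[m]$ is the $L^2_{t,\kappa}H^{-1}_\eta$ norm of $m\,\hat w(\xi)\overline{\hat w'(\eta)}$. By duality with $H^1_\eta$,
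\[
\sum_j[m_jq]^2\lesssim\cB\,\sup\sum_j\big(|m_j|^2+|\nabla m_j|^2\big).
\]
By \eqref{q0}, for large $s_0$ the supremum is finite for the two families
\[
\lambda^s\Lambda(\lambda)^{1/2}\mu^{s_0/2+1}\frac{p_\lambda(\xi)p_\mu(\eta)}{q}\quad(8\mu\le\lambda),\qquad
\lambda^{s+s_0/2+1}\frac{p_\lambda(\xi)p_\mu(\eta)}{q_0}\quad(\mu\approx\lambda).
\]
The resulting functions of $h$ have frequency $O(\mu)$. Bernstein's inequality bounds their values at $h$ by $\mu^{1/2}\la h\ra$ times the weighted norm. This gives (a), and (b) for opposite signs. For equal signs we use
\[
|f\partial_xg-g\partial_xf|^2=|\partial_x(f\bar g)|^2-\partial_x|f|^2\,\partial_x|g|^2 .
\]
Finally, (c) follows from (b) and $\|f\|_{L^\infty}^6\lesssim\|f\|_{L^2}^2\|\partial_x|f|^2\|_{L^2}^2$, applied to $f=\tu_\lambda$.
\end{proof}

\subsection{Null densities}
Write $d_{ij}=\xi_i-\xi_j$. A density in $\cF^k$ of degree $n\ge4$ is \emph{null} if it is a sum of densities supported in the unbalanced regions, and of densities supported in the balanced region with symbols
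\[
m\,d_{ij}d_{lr}\quad(n=4,5;\ i,j,l,r\text{ distinct}),\qquad m\,d_{ij}\quad(n=6,7),\qquad m\quad(n\ge8).
\]
Here $m$ is a symbol of class $\cF^k$.

\begin{lemma}\label{l:null}
Let $F\in\cF^{2s}$ be null, with exponent $\nu$. If $n=4$ and $s_0\gg\nu$, then $\|F(\tu,\tz)\|_{L^1_{t,x}}\lesssim\cB$. If $n\ge5$ and $s\gg\nu$, then $\|F(\tu,\tz)\|_{L^1_{t,x}}\lesssim\epsilon\cB$.
\end{lemma}

\begin{proof}
We use Lemma~\ref{l:kernel}, numbering the entries by decreasing dyadic frequency. Call a frequency \emph{high} if it is comparable to $\lambda_1$. Call a pair of entries \emph{good} if their frequencies are not comparable, or if the symbol has the corresponding factor $d_{ij}$. By Lemma~\ref{l:bi}, a good pair with frequencies $\lambda\ge\mu$ contributes $\cB^{1/2}\lambda^{-s}\mu^{-s_0/2}$ in $L^2_{t,x}$. Unused factors $d_{ij}$ are absorbed in the symbol, and unused entries are placed in $L^\infty_{t,x}$.

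Let $n=4$. In the unbalanced regions the pairs $(1,3)$, $(2,4)$ give $\beta_{\lambda_1}\beta_{\lambda_2}\lambda_3^{\nu-s_0/2}$, which sums to $O(\cB)$. In the balanced region there are two good pairs and three high frequencies. This gives $\cB\lambda_1^{\nu-s_0/2}$.

Let $n\ge5$. If $\lambda_4\ll\lambda_2$, we use the pairs $(1,4)$, $(2,5)$, and put the third entry in $L^\infty$. This gives $\epsilon\beta_{\lambda_1}\beta_{\lambda_2}\lambda_3^{\nu-s}$. Otherwise four frequencies are high, and it suffices to gain $\lambda_1^{-5s/2}$ from the entries.

For $n=5$ there are two good pairs, and we can arrange that the remaining entry is high. Indeed, if it is not, we exchange it with a member of one pair, and that pair remains good. The gain is then $\lambda_1^{1/2-3s}$.

For $n=6,7$ we use the good pair. We put the highest remaining entry in $L^\infty_tL^2_x$, and the next three in $L^6_tL^\infty_x$ by Lemma~\ref{l:bi}(c). The gain is $\lambda_1^{-s-s-s/2}$ if the pair contains a high frequency, and $\lambda_1^{-s-3s/2}$ if not.

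For $n\ge8$ we put the two highest entries in $L^\infty_tL^2_x$, and the next six in $L^6_tL^\infty_x$.
\end{proof}

We call a density \emph{negligible} if it has degree at least five and its $L^1_{t,x}$ norm is $O(\epsilon\cB)$.

\subsection{The sextic densities}
Let $d(\xi)$ be real, with derivatives $O(\la\xi\ra^{k+\nu})$ for some $k\le2s$. Set
\[
Z[d](u,z)=\chi(D)\sum_\lambda\Re\big(\bar V_\lambda\cdot(dp_\lambda)(D)V_\lambda\big),\qquad V_\lambda=|\tilde P_\lambda u|^2\tilde P_\lambda z .
\]
This is a density in $\cF^k$ with balanced support, and $\tr_6Z[d]=d|A|^4|B|^2$. If $d\ge0$, then $\int Z[d]\,dx\ge0$. We also need a weighted form of this positivity.

\begin{lemma}\label{l:Z}
If $|d|\le d_*$, and $G$ is real with $\|G\|_{L^\infty}+\|G'\|_{L^1}\le1$, then
\[
\Big|\int G\,Z[d]\,dx\Big|\lesssim\int Z[d_*]\,dx+\cA^6 .
\]
\end{lemma}

\begin{proof}
Move $\chi(D)$ onto $G$ and normalize again. Let $m\ge0$ be a multiplier with kernel $K$, and let $P\ge0$ be a function. The integral $\int P\,\Re(\bar V m(D)V)\,dx$ differs from the nonnegative number $\int\overline{\sqrt PV}\,m(D)(\sqrt PV)\,dx$ by at most
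\[
\iint|K(x-y)|\big(\sqrt{P(x)}-\sqrt{P(y)}\big)^2|V(x)V(y)|\,dxdy\le\|xK\|_{L^1}\|P'\|_{L^1}\|V\|_{L^\infty}^2 .
\]
Apply this with $P=1\pm G$, $m=(d_*\pm d)p_\lambda$ and $V=V_\lambda$. The errors are $O(\lambda^{2s+\nu-3s}\cA^6)$, and hence summable. To conclude we use
\[
(1+G)(d_*\pm d)+(1-G)(d_*\mp d)=2(d_*\pm Gd).\qedhere
\]
\end{proof}

\section{Energy estimates and conservation laws}\label{s:df}

\subsection{The division problem}
For $F,F'\in\cF^k$ of degree $n$, write $F\sim F'$ if their symbols differ by $-i\Omega b+i\kappa r$ with $b\in\cE^k$ and $r\in\cF^k$. By Lemma~\ref{l:Dt}, the density
\begin{equation}\label{step}
F-F'(\tu,\tz)-D_tb-\partial_xr
\end{equation}
then lies in $\cF^k$ and has degree greater than $n$.

\begin{lemma}\label{l:div}
Let $F\in\cF^k$ be an $n$-linear form with symbol $m$. If its charge is nonzero, assume (K).
\begin{enumerate}[label=(\alph*)]
\item If $n=3,4$, the charge is nonzero, and $F$ depends only on $u$, then $F\sim0$.
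\item Suppose the entries are $(u,\bar u,z,\bar z)$, and $m$ vanishes on the resonant set and has weight $\lambda_1^{k-1}$ in $\cU_{14}\cup\cU_{23}$. Then $F\sim0$.
\item If the entries are $(u,\bar u,u,\bar u)$ and $m$ vanishes on the diagonal, then $F\sim F'$ with $F'$ null.
\item Let $5\le n\le7$, and in the neutral case assume that $m$ vanishes on the diagonal. Then $F\sim F'$ with $F'$ null.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a)--(c) we work on $H$, using \eqref{restrict}.

For (a) and (b) we take $b=im/\Omega$. In (b), division by $x_1$ or $x_2$ preserves the symbol bounds: we divide directly where $|x_i|\ge1$, and use Taylor's formula elsewhere. By Lemma~\ref{l:res}, the weight in $\cU_{ij}$ is divided by $\lambda_1\Lambda$ for equal signs, and by $\Lambda$ for opposite signs. Hence $b\in\cE^k$.

(c) Symmetrize $m$ in $(\xi_1,\xi_3)$ and in $(\xi_2,\xi_4)$. Then $m(\zeta,-x_1,-x_2)=m(\zeta,x_1,x_2)$. With $\chi_0=\chi(x_1)\chi(x_2)$, put
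\begin{equation}\label{F4}
m'=\chi_0\big(m(\zeta,x_1,0)+m(\zeta,0,x_2)\big)+(1-\chi_0)m .
\end{equation}
The difference $m-m'$ has balanced support and vanishes on the resonant set, so (b) applies to it. The first two terms in \eqref{F4} are even in $x_1$, respectively $x_2$, and vanish when that variable is zero. So they are divisible by $x_1^2=-d_{12}d_{34}$, respectively $x_2^2=d_{14}d_{23}$. The balanced part of the last term is divisible by $x_1^2+x_2^2$. We extend the quotients off $H$ and keep the factors $d_{ij}$. The result is null.

(d) We may assume that the support is balanced. In the neutral case $n=6$, and $m=\sum m_jd_{1j}$. This follows from Taylor's formula near the diagonal, and from division by $\sum d_{1j}^2$ away from it.

For nonzero charge $q$, let
\[
\Delta=\Omega^2+\kappa^2+\sum_{i,j,l,r\text{ distinct}}d_{ij}^2d_{lr}^2\quad(n=5),\qquad
\Delta=\Omega^2+\kappa^2+\sum d_{ij}^2\quad(n=6,7).
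\]
It suffices to show that $\Delta\gtrsim\lambda_1^{-\nu}$, for then $m=(m/\Delta)\Delta$ is the required decomposition. We may assume $\Delta\le1$.

If $n=6,7$, we are within $O(\Delta^{1/2})$ of a diagonal point $\zeta$. At that point $\Omega-v(\zeta)\kappa=q\,\ell(\zeta)$.

If $n=5$, order the frequencies as $y_1\le\dots\le y_5$. Since $(y_4-y_1)(y_5-y_2)\le\Delta^{1/2}$, we are within $O(\Delta^{1/4})$ of a point of $H$ where four frequencies have a common value $\zeta$. At that point $|\Omega|=|a(q'\zeta)-q'a(\zeta)|$ with $q'$ even.

In both cases the lower bound follows from \eqref{harm}, because $\nabla\Omega$ is bounded.
\end{proof}

Beyond degree four there is therefore only one obstruction.

\begin{proposition}\label{p:high}
Let $k\le2s$, and let $F\in\cF^k$ have degree at least five, with $\tr_6F=0$. Then $F-D_tb-\partial_xr$ is negligible for some $b\in\cE^k$ and $r\in\cF^k$ of degree at least five.
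\end{proposition}

\begin{proof}
We apply Lemma~\ref{l:div}(d) and \eqref{step} in degrees $5$, $6$ and $7$, in this order. The null terms are negligible by Lemma~\ref{l:null}.

We must check that the first step does not change $\tr_6$. If $b$ is quintic, then $\tr b$ starts in degree six, so $\tr D_tb$ starts in degree eight by \eqref{trace}. If $F'$ is quintic, then $\tr_6F'(\tu,\tz)=0$, since $\tu\circ\Psi$ has no quadratic part. Thus, after collecting forms with the same entries, the neutral sextic symbols vanish on the diagonal.

What remains has degree at least eight. Under (G) it is null, and $\tu=u$. Under (K), $\Lambda$ is bounded, and we use \eqref{fixed} and Lemma~\ref{l:bi}(c).
\end{proof}

\subsection{Density-flux identities}
For a real symbol $\phi\in S^k$, let $e_\phi$ and $f_\phi$ be the real quadratic densities with signs $(+,-)$ and symbols
\[
\phi\big(\tfrac{\xi_1+\xi_2}2\big)\chi(\xi_1-\xi_2),\qquad
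a[\xi_1,\xi_2]\,\phi\big(\tfrac{\xi_1+\xi_2}2\big)\chi(\xi_1-\xi_2).
\]
For the linear flow they satisfy $\partial_te_\phi+\partial_xf_\phi=0$.

\begin{proposition}\label{p:df}
Let $k_0\le k\le2s$. There are real densities $e^\phi\in\cE^k$ and $f^\phi\in\cF^k$, with quadratic parts $e_\phi$ and $f_\phi$, such that
\begin{equation}\label{df}
D_te^\phi+\partial_xf^\phi=R^\phi:=F_4(\tu)+Z[2\phi\,\Im c_5](u,u)+\text{negligible},
\end{equation}
where $F_4\in\cF^k$ is quartic and null. The exponents $\nu$ do not depend on $k$. Moreover:
\begin{enumerate}[label=(\alph*)]
\item On the diagonal, corresponding cubic symbols of $e^\phi\circ\Psi$ and $f^\phi\circ\Psi$ form a multiple of the vector $(\xi,a(\xi))$.
\item There is a function $\beta(\xi)$, independent of $\phi$, such that
\[
\tr f^\phi-v\tr e^\phi=\tfrac12(c_3\phi'+\beta\phi)|A|^4+O(|A|^6).
\]
\end{enumerate}
Under (G), $e^\phi$ has only quadratic and quartic terms.
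\end{proposition}

\begin{proof}
The density $D_te_\phi+\partial_xf_\phi\in\cF^k$ has degree at least three. We remove its cubic part by Lemma~\ref{l:div}(a). Whatever corrections we add, \eqref{trace} gives
\begin{equation}\label{tr-e}
\tr(D_te+\partial_xf)=2\phi\,\Im c_5|A|^6+O(|A|^8).
\end{equation}
So the neutral quartic symbol vanishes on the diagonal. By Lemma~\ref{l:div}(a),(c), we can reduce the quartic part to a null term $F_4(\tu)$.

The symbol of $F_4$ vanishes whenever three frequencies agree. Since $\tu\circ\Psi=w+O(w^3)$, it follows that $\tr_6F_4(\tu)=0$. By \eqref{tr-e}, we can now subtract $Z[2\phi\Im c_5]$ from the remainder and apply Proposition~\ref{p:high}. Under (G) this last step adds no corrections. Taking real parts gives \eqref{df}.

Next we compose \eqref{df} with $\Psi$, which gives an identity for the flow \eqref{reduced}. Let $\check e_n,\check f_n$ be the symbols of $e^\phi\circ\Psi$ and $f^\phi\circ\Psi$. In degree three, $\Omega\check e_3=\kappa\check f_3$ on the diagonal, where $(\kappa,\Omega)=q(\xi,a(\xi))$ with $q$ odd. Cubic terms occur only under (K), and then $(\xi,a(\xi))\ne0$. This proves (a).

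In degree four, the neutral symbols satisfy $-i\Omega\check e_4+i\kappa\check f_4+m=F_4$ after symmetrization. Here $m$ comes from inserting $C_3$ into $e_\phi$. We evaluate at the point $(\xi+h,\xi-h,\xi+h,\xi-h)$, where symmetrization has no effect. There
\[
\kappa=4h,\qquad\Omega=4hv(\xi)+O(h^3),\qquad F_4=O(h^2).
\]
With $c(h)=c_3(\xi+h,\xi-h,\xi+h)$ we also have
\[
m=-i\phi(\xi+h)c(h)+i\phi(\xi-h)\overline{c(-h)}=-2ih\big(c_3\phi'+\Re c'(0)\,\phi\big)+O(h^2).
\]
The terms of order $h$ give (b), with $\beta=\Re c'(0)$.
\end{proof}

\section{The interaction Morawetz identity}\label{s:mor}

We now fix $s_0$, large compared to $k_0$ and to the exponents in (D), \eqref{q0} and Proposition~\ref{p:df}. In the strictly defocusing case we also take it large compared to the exponent in the lower bound for $c_3$. From here on $\nu$ may depend on $s_0$, and $s$ is chosen last. The case $n=4$ of Lemma~\ref{l:null} will be used only for $F_4$ in \eqref{df}.

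Let $\phi=\tau\psi\in S^{2s}$, and define
\[
\mathbf I=\iint_{x>y}e^\phi(u)(x)\,e^\psi(z)(y)-e^\psi(u)(x)\,e^\phi(z)(y)\,dxdy .
\]
By \eqref{df},
\begin{equation}\label{mor}
\frac{d\mathbf I}{dt}=\int J\,dx+\mathbf K,
\end{equation}
where
\[
J=f^\phi(u)e^\psi(z)-e^\phi(u)f^\psi(z)-f^\psi(u)e^\phi(z)+e^\psi(u)f^\phi(z).
\]
The term $\mathbf K$ is a sum of four integrals $\int GR\,dx$. In each, $R$ is a source term from \eqref{df} and $G$ is a primitive of one of the densities. By \eqref{fixed},
\begin{equation}\label{I-bd}
|\mathbf I|\lesssim\epsilon^4,\qquad\|G\|_{L^\infty}+\|G'\|_{L^1}\lesssim\epsilon^2 .
\end{equation}

\begin{proposition}\label{p:mor}
Let $d_*=\frac12c_3\psi^2\tau'$. There are $b\in\cE^{2s}$ and $r\in\cF^{2s}$, of degree at least four, such that
\[
J=\chi(D)|Q(\tu,\tz)|^2+Z[d_*](u,z)+Z[d_*](z,u)+D_tb+\partial_xr+\text{negligible}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: symbol classes.} Each factor in $J$ has bounded output frequency. So in an unbalanced region both high frequencies belong to the same factor, and the weight is at most $\lambda_1^{2s}\Lambda\lambda_3^{2s_0}$. Thus $J\in\cF^{2s}$.

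The density $\cQ=\chi(D)|Q(u,z)|^2$ has entries $(u,\bar u,z,\bar z)$ and symbol $\chi(\kappa)q(\xi_1,\xi_4)q(\xi_2,\xi_3)$. For $|\xi|\gg\la\eta\ra$, the formula
\begin{equation}\label{q2}
q^2=\psi(\xi)\psi(\eta)(\tau(\xi)-\tau(\eta))(v(\xi)-v(\eta))
\end{equation}
and \eqref{trans} show that each $\xi$ derivative of $q$ gains $\la\xi\ra^{-1}\la\eta\ra^\nu$. Hence $\cQ$ has weight $\lambda_1^{2s}\Lambda$ wherever each factor $q$ contains one high frequency.

In the remaining regions $\cU_{14}$ and $\cU_{23}$, its derivatives are $O((\lambda_1\lambda_3)^{s+\nu})$ by \eqref{q0}. For large $s$ this gives the weight $\lambda_1^{2s-1}$. The quartic part $J_4$ of $J$ vanishes in these two regions.

\smallskip
\emph{Step 2: the quartic part.} The symbol of $J_4$ contains the factor $a[\xi_1,\xi_2]-a[\xi_3,\xi_4]$. It therefore vanishes at $(\xi,\eta,\eta,\xi)$, as does the symbol of $\cQ$. At $(\xi,\xi,\eta,\eta)$ both symbols equal \eqref{q2}. By Lemma~\ref{l:div}(b), $J_4\sim\cQ$. So there are quartic $b_4,r_4$ for which
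\[
F=J-\cQ(\tu,\tz)-D_tb_4-\partial_xr_4\in\cF^{2s}
\]
has degree at least five.

\smallskip
\emph{Step 3: the sextic trace.} As for $F_4$, we have $\tr_6\cQ(\tu,\tz)=0$. Also $\tr_4b_4$ is a multiple of $|A|^2|B|^2$, so $\tr_6D_tb_4=0$ by \eqref{trace}. Hence $\tr_6F=\tr_6J$.

The products of two cubic terms in $\tr_6J$ cancel by Proposition~\ref{p:df}(a). In the remaining products both factors are neutral, and we may replace each $f$ by $f-v(\xi)e$. By Proposition~\ref{p:df}(b), the first two terms of $J$ contribute
\[
\tfrac12(c_3\phi'+\beta\phi)\psi|A|^4|B|^2-\tfrac12\phi(c_3\psi'+\beta\psi)|A|^2|B|^4 .
\]
From this we subtract the same expression with $\phi$ and $\psi$ exchanged. The terms with $\beta$ cancel, and $\phi'\psi-\phi\psi'=\psi^2\tau'$. Thus
\[
\tr_6F=d_*\big(|A|^4|B|^2+|A|^2|B|^4\big).
\]
We conclude by applying Proposition~\ref{p:high} to $F-Z[d_*](u,z)-Z[d_*](z,u)$.
\end{proof}

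\section{The bootstrap argument}\label{s:boot}

Here we prove Theorems~\ref{t:global} and \ref{t:long}.

\subsection{The a priori bounds}\label{s:apriori}
\emph{The defocusing case.} Assume (D), and let
\[
\cZ=\int_0^T\!\!\int Z[d_*](u,u)\,dxdt\ge0 .
\]
Since $d_*\approx c_3\la\xi\ra^{2s+2s_0-1}$, we have $|\phi\,\Im c_5|\lesssim d_*$ for every $\phi\in S^{2s}$. Lemmas~\ref{l:bi}(c), \ref{l:null} and \ref{l:Z} then give
\begin{equation}\label{source}
\int_0^T\Big|\int GR^\phi\,dx\Big|\,dt\lesssim\sup_t\big(\|G\|_{L^\infty}+\|G'\|_{L^1}\big)(\cB+\cZ).
\end{equation}
We integrate \eqref{mor} in time, using \eqref{I-bd}, \eqref{source} and Proposition~\ref{p:mor}. The boundary terms from $b$ are $O(\epsilon^4)$ by \eqref{fixed}. We obtain
\[
\|Q(\tu,\tz)\|_{L^2_{t,x}}^2+\int_0^T\!\!\int Z[d_*](u,z)+Z[d_*](z,u)\,dxdt\lesssim\epsilon^4+\epsilon\cB+\epsilon^2\cZ .
\]
All terms on the left are nonnegative. We take first $z=u$, and then the supremum over translates. Since $\cB$ and $\cZ$ are finite, for small $\epsilon$ this gives
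\begin{equation}\label{main-bd}
\cB+\cZ\lesssim\epsilon^4 .
\end{equation}

Now use \eqref{df} with the symbol $\la\xi\ra^{2s}$. By \eqref{fixed}, the integral of its density is $\|u\|_{H^s}^2+O(\epsilon^3)$. Hence \eqref{source} with $G=1$ gives
\[
\|u(t)\|_{H^s}^2\le\|u_0\|_{H^s}^2+O(\epsilon^3).
\]
This improves \eqref{boot}. By continuity, \eqref{boot} and \eqref{main-bd} hold for as long as the smooth solution exists.

The $L^6_tL^\infty_x$ bound follows from Lemma~\ref{l:bi}(c). In the strictly defocusing case we have $\lambda^{2s}p_\lambda^6\lesssim d_*$. Applying Proposition~\ref{p:high} to $\lambda^{2s}\chi(D)|u_\lambda|^6-Z[\lambda^{2s}p_\lambda^6](u,u)$, we get
\begin{equation}\label{L6}
\lambda^{2s}\|u_\lambda\|_{L^6_{t,x}}^6\lesssim\epsilon^4,
\end{equation}
which proves (iii). Summing the bounds in Lemma~\ref{l:bi} gives (iv) for $\tu$. Under (G), $\tu=u$. In the strictly defocusing case the terms containing $u-\tu$ are at least cubic, and are bounded by (iii).

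\medskip
\emph{The conservative case.} Assume only (C). For all the densities $Z[d]$ above, \eqref{fixed} and Lemma~\ref{l:bi}(c) give
\[
\|Z[d]\|_{L^1_{t,x}}\lesssim\epsilon^2\int_0^T\cA^4\,dt\lesssim(\epsilon^{10}T)^{1/3}\cB^{2/3}.
\]
The Morawetz identity now yields $\cB\lesssim\epsilon^4+\epsilon\cB+(\epsilon^{10}T)^{1/3}\cB^{2/3}$. Hence $\cB\lesssim\epsilon^4+\epsilon^{10}T$, and the energy identity gives
\[
\|u(t)\|_{H^s}^2\le\|u_0\|_{H^s}^2+O(\epsilon^3+\epsilon^{10}T).
\]
This improves \eqref{boot} for $T\le c\,\epsilon^{-8}$. In both cases negative times are treated in the same way.

\subsection{Existence}
Let $P=\chi(D/L)$. Replace $N(u)$ by $PN(Pu)$, and $u_0$ by $Pu_0$. The new problem has a smooth solution for as long as its $L^2$ norm is bounded. It satisfies (N) uniformly in $L\ge1$, with $g$ replaced by $\chi(\xi/L)^2g[Pu]$.

Under (G), the new coefficients are $\chi(\xi/L)^4c_3$ and $\chi(\xi/L)^6c_5$. So (C) and (D) are preserved, and the a priori bounds are uniform in $L$. In the strictly defocusing case \eqref{L6} holds for $\lambda\ll L$. A weak limit as $L\to\infty$ is the required solution. The nonlinearity passes to the limit by local compactness in lower Sobolev norms.

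Under (K), $\Lambda$ is bounded. For $\|u\|_{H^s}\le1$ and every $\sigma\ge s$, Lemma~\ref{l:Dt} and \eqref{fixed} give
\[
\Big|\frac d{dt}\|u\|_{H^\sigma}^2\Big|\lesssim\|u\|_{H^s}\|u\|_{H^\sigma}^2,
\]
uniformly in $L$. Thus, for small smooth data, \eqref{eq} itself has a smooth solution which persists while its $H^s$ norm is small. The a priori bounds apply to it. We then approximate $u_0$ and take a weak limit.

Finally, $t\mapsto\|u(t)\|_{L^\infty}$ is Lipschitz. Under (D) it belongs to $L^6(\R)$, so it tends to zero.

\subsection{Uniqueness}\label{s:uniq}
We use a weight of Doi type \cite{Doi}, together with the reverse momentum of \cite{IT4}. Let $u,u'\in L^\infty H^s$ be solutions with the same small data. Both are continuous in $H^{s-1}$. After lowering $s$ by one and shortening the interval, we may therefore assume that both have size $O(\epsilon)$.

Fix $\omega\approx\la x\ra^{-2}$ with $\hat\omega$ supported in $[-\frac12,\frac12]$. Set $w=u-u'$ and
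\[
\rho=\omega*\sum_\mu\mu^s(|u_\mu|^2+|u'_\mu|^2),\qquad G=\int_{-\infty}^x\rho,\qquad Y=\sum_{\lambda\ge2}\Lambda(\lambda)\int\rho|w_\lambda|^2\,dx .
\]
Then $|G|+|G_t|\lesssim\epsilon^2$. Also $|u_\mu(x+h)|\lesssim\mu^{(1-s)/2}\la h\ra\rho(x)^{1/2}$, and likewise for $u'$.

For real $\phi\in S^0$, consider $R=\partial_te_\phi(w)+\partial_xf_\phi(w)$. It is a sum of forms with two entries $w$ and the other entries $u$ or $u'$. The pieces in which $u$ or $u'$ has frequency comparable to $\lambda_1$ are $O(\|w\|_{L^2}^2)$ in $L^1$. The other pieces have weight $\Lambda$, by \eqref{comm}. Under (G) they contain at least two entries $u$ or $u'$, and under (K) the weight is bounded. So Lemma~\ref{l:kernel} gives
\[
\|R\|_{L^1}\lesssim Y+\|w\|_{L^2}^2 .
\]
With $\phi=1$ we get $\frac d{dt}\|w\|_{L^2}^2\le C_1(Y+\|w\|_{L^2}^2)$.

Next take $\phi=v^{-1}\sum_{\lambda\ge2}\Lambda(\lambda)p_\lambda^2$. Then $f_\phi(w)$ differs from $\chi(D)\sum_{\lambda\ge2}\Lambda(\lambda)|w_\lambda|^2$ by a density of weight $\Lambda/\lambda_1$. Hence, for small $\epsilon$,
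\[
\frac d{dt}\int Ge_\phi(w)\,dx\ge\tfrac12Y-C\|w\|_{L^2}^2 .
\]
Gronwall's inequality for $\|w\|_{L^2}^2-2C_1\int Ge_\phi(w)\,dx\approx\|w\|_{L^2}^2$ gives $w=0$. This completes the proofs of Theorems~\ref{t:global} and \ref{t:long}.

\section{Quasilinear Klein--Gordon flows}\label{s:kg}

Here we prove Theorem~\ref{t:kg}. By the classical local theory \cite{Ho}, it suffices to bound smooth solutions with $\|w\|_{H^s}\lesssim\epsilon$. Write \eqref{kg} as
\[
\Phi_{tt}+2\beta\Phi_{tx}+\big(\beta^2-(1+\alpha)^2\big)\Phi_{xx}+\Phi=f,
\]
where $\alpha,\beta$ are smooth real functions of $(\Phi,\Phi_t,\Phi_x)$ vanishing at zero. Let $T_y$ be the paraproduct with symbol $\chi(10D_x/\la\xi\ra)y(x)$, which is real for real $y$. Put
\[
\mathbf D=\partial_t+T_\beta\partial_x,\qquad\mathbf J=(1+T_\alpha)\la D\ra,\qquad u=\mathbf J\Phi+i\mathbf D\Phi=w+\Theta .
\]
Here $\Theta$ is obtained from $w$ by a paradifferential operator of order zero with $O(\epsilon)$ coefficients. So $u$ and $w$ have comparable $H^s$, $\cA$ and $W^{s/4,6}$ norms. Computing $(i\mathbf D-\mathbf J)u$, we find
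\[
i\partial_tu-\la D\ra u=T_\alpha\la D\ra u+T_\beta Du+\Xi,\qquad\Xi=i[\mathbf D,\mathbf J]\Phi-(\mathbf D^2+\mathbf J^2)\Phi .
\]
We eliminate $\Phi_{tt}$ from $\Xi$ using the equation, including in $\alpha_t$ and $\beta_t$. The terms with two derivatives on the highest frequency cancel. It follows that $\Xi$ and $\Theta$ are finite sums of forms of order $W=1$. Their entries are $w$ and smooth functions of $(\Phi,\Phi_t,\Phi_x)$ which vanish at zero.

Forms of order $1$ are closed under composition. For large $s$, a dyadic decomposition gives
\[
\|M(u_1,\dots,u_n)\|_{H^s}\lesssim\sum_j\|u_j\|_{H^s}\prod_{l\ne j}\cA(u_l).
\]
Call $y$ a \emph{remainder} if $\|y\|_{H^s}\lesssim\epsilon\cA^6$. A form of order $1$ is a remainder if it has degree at least seven, or if one entry is a remainder. By Moser's estimate, so is a smooth function of $(\Phi,\Phi_t,\Phi_x)$ vanishing to order seven.

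We expand the smooth functions by Taylor's formula, and substitute $w=u-\Theta$ six times. Then each of $\alpha,\beta,\Xi$ is a finite sum of forms of order $1$ in $u$, plus a remainder. For $\alpha$ and $\beta$ we may take both parts real. Thus
\[
i\partial_tu-\la D\ra u=N(u)+T_{y_1}\la D\ra u+T_{y_2}Du+y_3,
\]
where $N$ satisfies (N), the $y_j$ are remainders, and $y_1,y_2$ are real. The symbol $\la\xi\ra$ satisfies (A) and (K).

Up to degree six, the substitution $w\mapsto u$ maps Stokes waves to Stokes waves, with the new amplitude $A(1+O(|A|^2))$. This preserves $c_3$. Under (C) it also preserves $\Im c_5$, by the last formula in \eqref{trace}.

It remains to account for the $y_j$. For $e\in\cE^{2s}$, the difference $\partial_te-D_te$ is a sum of densities with one entry $y_j$. They lie in $\cF^{2s}$ by the proof of Lemma~\ref{l:Dt}. Since $\Lambda$ is bounded, \eqref{fixed} and Lemma~\ref{l:bi}(c) give
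\[
\|\partial_te-D_te\|_{L^1_{t,x}}\lesssim\epsilon^2\int_0^T\cA^6\,dt\lesssim\epsilon^4\cB .
\]
This is smaller than the negligible terms. So Section~\ref{s:apriori} applies unchanged, and Theorem~\ref{t:kg} follows.

\section{Growth in the focusing case}\label{s:sharp}

Here we prove Theorem~\ref{t:sharp}. We shift the frequency, pass to a moving and rotating frame, and rescale time and amplitude, so that
\[
\xi_0=0,\qquad a(0)=a'(0)=0,\qquad a''(0)=2,\qquad c_3(0)=-2 .
\]
The map $u\mapsto\bar u(-t,-x)$ conjugates the symbols, so we may assume $\Gamma>0$. We write \eqref{eq} as $u_t=\cV(u)$. Gradients and adjoints refer to $(f,g)=\Re\int f\bar g\,dx$, and $\mathrm d$ denotes the differential.

The limiting equation is the focusing cubic NLS, with the soliton $\sQ=\sech$. Let
\[
\cL f=-f''+f-4\sQ^2f-2\sQ^2\bar f .
\]
We use the following classical facts \cite{W}. The kernel of $\cL$ is spanned over $\R$ by $i\sQ$ and $\sQ'$. The operator $\cL$ maps the Schwartz space onto the Schwartz functions orthogonal to this kernel. For large $K$,
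\begin{equation}\label{coercive}
(\cL f,f)+K\big((f,\sQ)^2+(f,i\sQ)^2+(f,\sQ')^2\big)\gtrsim\|f\|_{H^1}^2 .
\end{equation}

\subsection{Three almost conserved quantities}
Fix an even $k\ge k_0$, and take $s\gg k$. Let $\phi_0=1$, $\phi_1=\xi$ and $\phi_2=\xi^2+\xi^k$, all viewed as symbols in $S^k$. Set
\[
E_j=\int e^{\phi_j}\,dx,\qquad G_j(u)=\mathrm dE_j(u)\cV(u).
\]
We claim that, on $H$,
\begin{equation}\label{vanish}
\text{the symmetrized $n$-linear symbol of $G_j$ is $O(|\xi|^{j+6-n})$ at the origin.}
\end{equation}
For $n=4$, the symbol near the origin is given by \eqref{F4}. It uses only the resonant values
\begin{equation}\label{resval}
m(\xi,\xi,\eta,\eta)=\phi_j(\xi)\Im c_3(\xi,\eta,\eta)+\phi_j(\eta)\Im c_3(\eta,\xi,\xi),
\end{equation}
and these vanish to order $j+2$ by hypothesis. For $n=6$, symmetry shows that the differential at the origin is a multiple of $\sum d\xi_l$ on $H$. So the value and the differential are determined by the restriction to the diagonal, which is $2\phi_j\Im c_5$ by \eqref{tr-e}. For $n\ge8$ there is nothing to prove.

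For $j=2$, the quartic symbol to be corrected is $-i\Omega+O(|\xi|^3)$. Hence the quartic symbol of $E_2$ equals $-1$ at the origin, and the leading part of $E_2$ is the NLS energy $\int|u_x|^2-|u|^4\,dx$.

\subsection{The approximate solution}
We seek
\[
U=\delta e^{i\theta+i\zeta(x-x_0)}R(y;\delta,\zeta),\qquad y=\delta(x-x_0),
\]
where
\[
\dot x_0=v(\zeta),\qquad\dot\theta=\delta^2+\zeta v(\zeta)-a(\zeta),\qquad\dot\delta=\delta^3b(\delta,\zeta),\qquad\dot\zeta=\delta^3\tilde b(\delta,\zeta).
\]
The equation becomes
\begin{equation}\label{profile}
a_\delta(D)R+R+N_\delta(R)=ib(1+y\partial_y+\delta\partial_\delta)R-\tilde b(y-i\delta\partial_\zeta)R .
\end{equation}
Here $a_\delta(\xi)=\delta^{-2}(a(\zeta+\delta\xi)-a(\zeta)-\delta\xi v(\zeta))$, and $N_\delta$ has the symbols $\delta^{n-3}c_n(\zeta+\delta\xi_1,\dots,\zeta+\delta\xi_n)$. Both act on Schwartz functions, and depend smoothly on $(\delta,\zeta)$ near zero.

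We solve \eqref{profile} in powers of $\delta$, with $b_0=\tilde b_0=0$. The leading term $R_0(\cdot;\zeta)$ is a rescaled $\sech$, equal to $\sQ$ at $\zeta=0$. The functions $i(1+y\partial_y)R_0$ and $yR_0$ span a complement of the range of the linearized operator. So at each order there are unique real $b_j,\tilde b_j$ and a unique Schwartz $R_j$ orthogonal to the kernel.

Equation \eqref{profile} is invariant under $(y,\delta,\tilde b)\mapsto(-y,-\delta,-\tilde b)$. Hence $b$ is even and $\tilde b$ is odd in $\delta$. Since $\nabla c_3$ is real on the diagonal, the source at first order is purely imaginary, and so $\tilde b_1=0$. Thus $b=O(\delta^2)$ and $\tilde b=O(\delta^3)$.

We truncate the series at a large order $M$. To find $b_2$ at $\zeta=0$, we use $\frac d{dt}E_0(U)=G_0(U)+O(\delta^M)$. The left side is $2b_2\delta^5+O(\delta^6)$. By \eqref{F4} and \eqref{resval},
\[
G_0(U)=2\delta^5\Big(\partial_1^2\Im c_3\int|(\sQ^2)'|^2\,dy+\Im c_5\int\sQ^6\,dy\Big)+O(\delta^6).
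\]
Both integrals equal $\frac{16}{15}$, so $b_2(0)=\frac8{15}\Gamma>0$.

We now solve $d\zeta/d\delta=\tilde b/b$ with $\zeta(0)=0$. This gives a smooth function $\zeta=O(\delta^2)$. With $W=e^{iy\zeta/\delta}R$ we arrive at
\begin{equation}\label{U}
U=\delta e^{i\theta}W(y;\delta),\qquad\dot\delta=\tfrac8{15}\Gamma\delta^5+O(\delta^6),\qquad\dot\theta=\delta^2+O(\delta^4),\qquad\dot x_0=O(\delta^2).
\end{equation}
Here $W$ is smooth in $\delta\in[0,\delta_0]$ with Schwartz values, and $W(\cdot;0)=\sQ$.

For functions we write $f=\mathcal O(\delta^j)$ if $f=\delta^je^{i\theta}V(y)$ with $V$ bounded in the Schwartz space. Thus $U_t-\cV(U)=\mathcal O(\delta^M)$. By \eqref{vanish}, $\nabla G_j(U)=\mathcal O(\delta^{j+5})$.

\begin{lemma}\label{l:crit}
There are real constants $\alpha_0,\alpha_1$ such that
\[
I=E_2+\alpha_1\delta^2E_1+(\delta^2+\alpha_0\delta^3)E_0
\]
satisfies $\nabla I(U)=\mathcal O(\delta^5)$.
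\end{lemma}

\begin{proof}
Write $\nabla E_j(U)=\delta^{j+1}e^{i\theta}F_j(y;\delta)$. The $F_j$ are smooth in $\delta$, and at $\delta=0$ they equal $2\sQ$, $-2i\sQ'$ and $-2\sQ$ respectively.

Differentiate $\mathrm dE_j\cV=G_j$ at $U$. Using \eqref{U} and the invariance of $E_j$ under rotations and translations, we get
\[
\big(\mathrm d\cV(U)-i\dot\theta+\dot x_0\partial_x\big)^*\nabla E_j(U)=\mathcal O(\delta^{j+5}).
\]
In the variable $y$, the adjoint operator is $\delta^2(\cL i+O(\delta))$. Write $F_2+F_0=\delta F+O(\delta^2)$. Adding the relations for $j=0$ and $j=2$ gives $\cL(iF)=0$. So $F$ is a real combination of $\sQ$ and $i\sQ'$, and we choose $\alpha_0,\alpha_1$ to cancel it.
\end{proof}

\subsection{Quadratic forms in the error}
With $\omega$ as in Section~\ref{s:uniq}, define
\[
\|\eta\|_*^2=\delta^2\|\eta\|_{L^2}^2+\|\partial_x\eta\|_{L^2}^2+\|\partial_x^{k/2}\eta\|_{L^2}^2,
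\]
\[
Y=\delta^2\int\omega(y)\Big(|\partial_x^2\eta_1|^2+\sum_{\lambda\ge2}\lambda^k\Lambda(\lambda)|\eta_\lambda|^2\Big)dx .
\]
A function $V(y)$ is \emph{slow} if all its derivatives are bounded. It is \emph{localized} if they are all $O(\la y\ra^{-2})$.

\begin{lemma}\label{l:hess}
Let $F$ be the integral of a multilinear form with two entries $\eta$ or $\bar\eta$, and the others slow. Assume that its symbol has polynomially bounded derivatives and vanishes to order $l$ at the origin. Let $W$ be its weight in the unbalanced region where the entries $\eta$ are high.
\begin{enumerate}[label=(\alph*)]
\item If $W=\lambda_1^k$ and $l\le2$, then $|F|\lesssim\delta^{l-2}\|\eta\|_*^2$.
\item If $W=\lambda_1^k\Lambda$, $l\le4$, and one slow entry is localized, then
\[
\delta^{6-l}|F|\lesssim Y+\delta^4\|\eta\|_*^2 .
\]
For $l\le3$ the right side can be replaced by $(Y^{1/2}+\delta^2\|\eta\|_*)(\delta Y^{1/2}+\delta^2\|\eta\|_*)$.
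\end{enumerate}
\end{lemma}

\begin{proof}
Write the symbol as $\sum_{|\alpha|=l}\xi^\alpha m_\alpha$, where $m_\alpha$ has weight $W\lambda_1^{-l}$. Using $\kappa=0$, we can arrange that the entries $\eta$ carry $i\le\lceil l/2\rceil$ and $j\le\lfloor l/2\rfloor$ derivatives. The other $l-i-j$ derivatives fall on slow entries, and each gives a factor $\delta$.

The dyadic pieces of slow functions decay faster than any power of the frequency. So in case (b), Lemma~\ref{l:kernel} gives
\[
|F|\lesssim\sum\delta^{l-i-j}n_in_j,\qquad n_i^2=\int\omega(y)\Big(|\partial_x^i\eta_1|^2+\sum_{\lambda\ge2}\lambda^k\Lambda(\lambda)|\eta_\lambda|^2\Big)dx .
\]
We conclude using $\delta n_2=Y^{1/2}$, and $\delta^{3-i}n_i\lesssim\delta Y^{1/2}+\delta^2\|\eta\|_*$ for $i\le1$. In case (a) we omit $\omega$ and $\Lambda$, and use $\delta^{1-i}n_i\lesssim\|\eta\|_*$ for $i\le1$.
\end{proof}

\subsection{Stability of the approximate solution}
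Choose $\delta(0)\approx\epsilon^2$ so that $u_0=U(0)$ has the required size. By \eqref{U}, $\delta$ reaches $\delta_0$ at a time $T\approx\epsilon^{-8}$. Suppose that $u$ is a solution on $[0,T]$ with $\|u\|_{L^\infty H^s}\le1$. We will show that $\|u(T)\|_{L^2}\ge\delta_0^{1/2}$, which proves the theorem.

By the implicit function theorem we can write
\[
e^{-i\vartheta(t)}u(t,x+h(t))=U+\eta,\qquad(\eta,iU)=(\eta,U_x)=0,\qquad\eta(0)=0,
\]
for as long as the bootstrap bound $\|\eta\|_*^2\lesssim\delta^M$ holds. With $S=-i\dot\vartheta+\dot h\partial_x$, we have
\[
\eta_t=\mathrm d\cV(U)\eta+SU+r .
\]
Here $r$ consists of $S\eta$, of terms at least quadratic in $\eta$, and of the error $\cV(U)-U_t$.

For large $s$, interpolation gives $\|\eta\|_{H^{k+\nu}}\lesssim\|\eta\|_{L^2}^{3/4}$. So in the quadratic expressions below, all contributions of $r$ and of $\cV(U)-U_t$ are $O(\delta^{9M/8-C})$. For large $M$ this is $O(\delta^{M+5})$, and we omit these terms. Up to such terms, differentiating the orthogonality conditions gives
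\begin{equation}\label{modul}
|\dot\vartheta|+\delta|\dot h|\lesssim\delta^{3/2}\|\eta\|_{L^2}.
\end{equation}
The remaining constants are independent of $M$ once $\delta_0=\delta_0(M)$ is small. This is because the low order Taylor coefficients of $W$ at $\delta=0$ do not depend on $M$.

\medskip
\emph{Step 1: the energy.} Let
\[
\cH=\mathrm d^2I(U)(\eta,\eta)+K\delta\big(\mathrm dE_0(U)\eta\big)^2 .
\]
Write $\eta=\delta e^{i\theta}f(y)$. By Lemma~\ref{l:hess}(a),
\[
\cH=2\delta^3(\cL f,f)+4K\delta^3(f,\sQ)^2+2\|\partial_x^{k/2}\eta\|_{L^2}^2+O(\delta)\|\eta\|_*^2 .
\]
The orthogonality conditions give $|(f,i\sQ)|+|(f,\sQ')|\lesssim\delta\|f\|_{L^2}$. Hence $\cH\approx\|\eta\|_*^2$ by \eqref{coercive}.

Let $G_I=\mathrm dI\,\cV$, with $\delta$ frozen. Differentiating this identity twice at $U$, we get
\[
\begin{aligned}
\frac d{dt}\mathrm d^2I(U)(\eta,\eta)={}&\mathrm d^2G_I(U)(\eta,\eta)-\mathrm dI(U)\,\mathrm d^2\cV(U)(\eta,\eta)\\
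&+\dot\delta\,\mathrm d^2(\partial_\delta I)(U)(\eta,\eta)+2\mathrm d^2I(U)(SU,\eta).
\end{aligned}
\]
The first term is $O(Y+\delta^4\|\eta\|_*^2)$, by \eqref{vanish} and Lemma~\ref{l:hess}(b). The other three are $O(\delta^6\|\eta\|_{H^{k/2}}^2)=O(\delta^4\|\eta\|_*^2)$, for the following reasons.
\begin{itemize}
\item In the second term, $\nabla I(U)=\mathcal O(\delta^5)$ and $\mathrm d^2\cV(U)$ contains a factor $U$.
\item In the third, $\dot\delta=O(\delta^5)$ and the coefficients of $\partial_\delta I$ are $O(\delta)$.
\item The last equals $-2\mathrm dI(U)S\eta$ by invariance. We bound it by Lemma~\ref{l:crit} and \eqref{modul}.
\end{itemize}
Since $\mathrm dE_0(U)SU=0$, we also have
\[
\frac d{dt}\big(\mathrm dE_0(U)\eta\big)=\mathrm dG_0(U)\eta=O(\delta^{9/2}\|\eta\|_{L^2}).
\]
Altogether,
\begin{equation}\label{Hdot}
\dot\cH\le C_1\big(Y+\delta^4\|\eta\|_*^2\big).
\end{equation}

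\medskip
\emph{Step 2: local smoothing.} To absorb $Y$, let
\[
\cM=\int G\,e_\phi(\eta)\,dx,\qquad G=\delta\int_{-\infty}^y\omega,\qquad
\phi=v^{-1}\Big(\xi^4p_1^2+\sum_{\lambda\ge2}\lambda^k\Lambda(\lambda)p_\lambda^2\Big).
\]
The symbol $\phi\in S^k$ vanishes to third order at zero. By Lemma~\ref{l:hess}(a), $|\cM|\lesssim\delta\|\eta\|_*^2$. There are four contributions to $\dot\cM$.

The linear flow gives $\int G_xf_\phi(\eta)\,dx$. The symbol of $f_\phi$ agrees, for $\xi_1=\xi_2$, with that of the quadratic expression in $Y$. Their difference is $\xi_1-\xi_2$ times a symbol which vanishes to third order at the origin. After integrating by parts, this contribution is $Y+\delta^3F$, with $F$ as in Lemma~\ref{l:hess}(b) and $l=3$.

The linearization of $N$ gives terms with the entry $G$ and at least two entries $U$. Their weight is $\lambda_1^k\Lambda$ by \eqref{comm}, and their symbols vanish to third order because $\phi$ does. So they also have the form $\delta^3F$ with $l=3$.

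The term with $G_t$ is $O(\delta^4\|\eta\|_*^2)$, since $\delta^{-4}G_t$ is slow by \eqref{U}.

In the term with $SU$ we move three derivatives onto $G$ and $U$. By \eqref{modul} it is then $O(\delta^6\|\eta\|_{L^2}^2)$.

Adding these, we obtain for small $\delta$
\begin{equation}\label{Mdot}
\dot\cM\ge\tfrac12Y-C\delta^4\|\eta\|_*^2 .
\end{equation}

\medskip
\emph{Step 3: conclusion.} Let $\tilde\cH=\cH-2C_1\cM\approx\|\eta\|_*^2$. While $\tilde\cH\le\delta^M$, the bounds \eqref{Hdot} and \eqref{Mdot} give
\[
\frac d{dt}\tilde\cH\le C_2\delta^{M+4},
\]
with $C_2$ independent of $M$. On the other hand, \eqref{U} gives $\frac d{dt}\delta^M\ge\frac12\Gamma M\delta^{M+4}$. We choose $M>2C_2/\Gamma$ large, and then $\delta_0$ small. Since $\tilde\cH(0)=0$, the bound $\tilde\cH\le\delta^M$ persists on $[0,T]$. Finally $\|U\|_{L^2}^2=2\delta+O(\delta^2)$, so $\|u(T)\|_{L^2}\ge\delta_0^{1/2}$. This proves Theorem~\ref{t:sharp}.

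\end{document}
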